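\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dB}{\dot B}
\newcommand{\db}{\bar\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\n}[1]{\|#1\|}

\begin{document}
\title[Sharp non-uniqueness of planar $L^2$ flows]{Sharp non-uniqueness of $L^2$ solutions to the Navier--Stokes equations on the whole plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a small compactly supported force for which the stationary Navier--Stokes equations on $\R^2$ have an infinite-dimensional family of small $L^2$ solutions, and we determine the critical Besov classes of forces in which non-uniqueness occurs. Without a force, every stationary $L^2$ solution vanishes, whereas every $L^2$ initial velocity generates infinitely many mild solutions in $C([0,\infty);L^2(\R^2))$.
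\end{abstract}
\maketitle

\section{Introduction}
We study the stationary Navier--Stokes equations on $\R^2$,
\begin{equation}\label{sNS}
-\Delta u+\PP\div(u\otimes u)=f,\qquad \div u=0,
\end{equation}
and the integral form of the unforced initial value problem,
\begin{equation}\label{NS}
u(t)=e^{t\Delta}u_0-\int_0^te^{(t-s)\Delta}\PP\div(u\otimes u)(s)\,ds.
\end{equation}
Here $\PP$ is the Helmholtz projection, and $f$ and $u_0$ are divergence-free. Our purpose is to decide when solutions in the critical space $L^2(\R^2)$ are unique.

We begin with earlier work. In dimension $n\ge3$, small stationary solutions are unique in $L^n$ by Chen \cite{Chen}, who treated forces $\div F$ with $F\in L^{n/2}$. Mild solutions are unique in $C([0,T];L^n)$ by Furioli--Lemari\'e-Rieusset--Terraneo \cite{FLT} and Lions--Masmoudi \cite{LM}. Fujii \cite{F1} showed that both results fail in slightly larger critical spaces. The regularity of stationary solutions that are only in $L^2_{\rm loc}$ was stated as an open problem by \v Sver\'ak \cite{Sv}. Counterexamples were given by Luo \cite{Luo} for $n\ge4$ and by Zhao \cite{Zhao} for $n=3$.

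For $n=2$, nontrivial unforced stationary flows on $\T^2$ were constructed in spaces larger than $L^2$ in \cite{LR,ABGN,CH}; see also \cite{F1}. Cheskidov--Hou \cite{CH}, improving \cite{LR}, excluded such flows in $L^2\cap B^{-1}_{\infty,1}(\T^2)$. These results leave $L^2$ itself undecided. For the initial value problem, Cheskidov--Luo \cite{CL} proved non-uniqueness in $C([0,T];L^p(\T^2))$ for $p<2$, and uniqueness in $C([0,T];L^2(\R^2))$ is listed as open in \cite{CH}.\footnote{The periodic version of this uniqueness statement is quoted in \cite{CL} as a consequence of \cite{FLT}. As recorded in \cite{CH}, however, that result concerns $n\ge3$.}

The work closest to ours is that of Fujii \cite{F2}. For each $q>1$ he found a small force in $\dB^{-2}_{2,q}(\R^2)$ for which \eqref{sNS} has two small solutions in $\dB^0_{2,q}(\R^2)$. He also observed that small solutions in $\dB^0_{2,1}(\R^2)$ are unique. Our first theorem replaces the two solutions by an infinite-dimensional family, localizes the force, and lowers the integrability exponent to $1$.

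\begin{thm}\label{thm1}
Let $q>1$ and $\varepsilon>0$. There are a divergence-free force $f$ supported in the unit disc and solutions $u_s$ of \eqref{sNS}, indexed by $s\in[-1,1]^{\N}$, such that
\[
\n f_{\dB^{-1}_{1,q}}+\sup_s\big(\n{u_s}_{\dB^1_{1,q}}+\n{u_s}_{L^2}\big)<\varepsilon .
\]
The map $s\mapsto u_s$ is injective, and Lipschitz from $\ell^\infty$ to $L^2$. Moreover, $f\in\dB^{-1}_{1,r}$ and $u_s\in\dB^1_{1,r}$ for all $r>1$.
\end{thm}

Since $\dB^{\sigma}_{1,q}\hookrightarrow\dB^{\sigma-2+2/p}_{p,q}$ for $1\le p\le\infty$, this contains \cite[Theorem 1.1]{F2}. The next theorem shows that the class of forces is optimal, even if the solutions are only required to be in $L^2$.

\begin{thm}\label{thm2}
There is $\varepsilon_0>0$ for which the following hold.
\begin{enumerate}
\item If $f=\PP\div F+f_0$ with $\n F_{L^1}+\n{f_0}_{\dB^{-3}_{\infty,1}}\le\varepsilon_0$, then \eqref{sNS} has at most one solution with $\n u_{L^2}\le\varepsilon_0$.
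\item If $f=0$, then $u=0$ is the only solution of \eqref{sNS} in $L^2(\R^2)$.
\item Let $\Omega\subset\R^2$ be open and $f\in C^\infty(\Omega)$. Every divergence-free distributional solution $u\in L^2_{\rm loc}(\Omega)$ of $-\Delta u+\div(u\otimes u)+\nabla p=f$ is smooth. In particular, unforced stationary solutions in $L^2(\T^2)$ are constant.
\end{enumerate}
\end{thm}

Thus, for $1\le p,q\le\infty$, \emph{small $L^2$ solutions are unique for all small forces in $\dB^{2/p-3}_{p,q}$ if and only if $q=1$.} By (2), the force in Theorem \ref{thm1} cannot be removed. It can be removed once the flow is allowed to depend on time.

\begin{thm}\label{thm3}
\begin{enumerate}
\item For some $T>0$, equation \eqref{NS} with $u_0=0$ has a solution that is nonzero at every $t\in(0,T]$ and belongs to $C([0,T];\dB^0_{2,q}(\R^2))$ for all $q>1$.
\item For every divergence-free $u_0\in L^2(\R^2)$, equation \eqref{NS} has infinitely many solutions in $C([0,\infty);L^2(\R^2))$.
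\end{enumerate}
\end{thm}

The new solutions have a moving point singularity and are not Leray solutions.

Let us describe the proofs. In complex notation, the trace-free part of $u\otimes u$ is represented by $u^2$. Near a singular point, the main part of $u$ at distance $r$ is the Stokes flow generated by a point stress of strength $A(r)=\int_{|z|<r}u^2$. This flow has size $|A(r)|/r$, so $A$ must be square integrable in $\tau=\log(1/r)$. The three theorems depend on whether the nonlinearity can make $A$ decay.

For Theorem \ref{thm1} we use the mechanism found by Fujii \cite{F2} on the Fourier side: a background flow with angular frequency $4$ and amplitude of order $1/\tau$ acts on the point stress, which has angular frequency $2$. In physical variables this gives $dA/d\tau\approx-4\bar A/\tau$, and the decaying solutions of this equation form a line. Instead of symmetrizing a pair of solutions as in \cite{F2}, we solve the full nonlinear problem with infinitely many singular points, which supply infinitely many free parameters.

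For Theorem \ref{thm2}, the key fact is that the kernel of $(-\Delta)^{-1}\PP\div$ contains no angular frequency $4$. This frequency is therefore summable over scales in every flow generated by an $L^1$ stress. We show that it is the only obstruction to uniqueness for small Oseen equations. The proof is by duality, as in \cite{LM}. It uses an integrating factor and a compensation estimate in the spirit of Wente \cite{We} and Rivi\`ere \cite{Ri}.

For Theorem \ref{thm3}, we move the point stress along a Weierstrass path of H\"older exponent $1/2$. The motion makes the flow anisotropic at every scale. This leads to $dA/d\tau\approx-cA^2$, whose solution $A\approx1/(c\tau)$ is square integrable. The logarithmic profile and the passage to general data have analogues for the doubly critical semilinear heat equation \cite{NiS,MT}. Moving singularities were constructed for that equation in \cite{Ta}, and for the three-dimensional Navier--Stokes equations with a force carried by a curve in \cite{KZ}.

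Section \ref{s2} contains notation and elementary lemmas, and Section \ref{s3} the stationary linear analysis. The three theorems are proved in Sections \ref{s4}--\ref{s6}.

\section{Preliminaries}\label{s2}
\subsection{Notation}
We write $\Delta_j$ for the Littlewood--Paley projections, $\n g_{\dB^\sigma_{p,q}}=\n{\{2^{\sigma j}\n{\Delta_jg}_{L^p}\}_j}_{\ell^q}$, and $\phi_\delta$ for a standard mollifier. The Fourier transform is unitary. We fix a smooth $\chi$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[3/4,\infty)$.

We identify points and vectors with complex numbers, and put $z=re^{i\theta}$, $\partial=(\partial_1-i\partial_2)/2$ and $\db=(\partial_1+i\partial_2)/2$. Then
\[
2\partial u=\div u+i\operatorname{curl}u,\qquad\nabla^\perp\psi=2i\db\psi,\qquad\PP\div(u\otimes u)=\PP\partial(u^2).
\]
Since $\PP g=(g-\db\partial^{-1}\bar g)/2$, the operator $\mc S=-(-\Delta)^{-1}\PP\partial$ is given by $\mc Sm=(\db^{-1}m-\db\partial^{-2}\bar m)/8=K*m$. Its kernel is the real-linear map
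\begin{equation}\label{K}
K(z)A=\frac1{8\pi}\Big(\frac Az+\frac{z\bar A}{\bar z^2}\Big)=\frac{e^{i\theta}}{4\pi r}\Re(Ae^{-2i\theta}).
\end{equation}
The Cauchy transform $\mc Cg=(\pi z)^{-1}*g$ inverts $\db$. It maps $L^{4/3}$ to $L^4$ and $L^{4/3}\cap L^4$ to $L^\infty$. The Beurling transform $\mc B=\partial\mc C$ is an isomorphism of $L^p$ for $1<p<\infty$, and satisfies $\mc B\db=\partial$ and $\int g\,\mc Bg'=\int g'\,\mc Bg$.

\subsection{Elementary lemmas}
A function $b$ is a \emph{bump of size $\lambda$ at scale $\rho$} if it is supported in a disc of radius $4\rho$ and $|\nabla^kb|\le\lambda\rho^{-1-k}$ for $k\le2$.

\begin{lemm}\label{bump}
A bump of size $\lambda$ satisfies $\n b_{\dB^1_{1,1}}\le C\lambda$. If $b_k$ is a bump of size $\lambda_k$ at scale $2^{-k}$, then $\n{\sum_kb_k}_{\dB^1_{1,q}}\le C\n{\{\lambda_k\}}_{\ell^q}$ for $1\le q\le\infty$.
\end{lemm}
\begin{proof}
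From $\n{\Delta_jb}_{L^1}\le C\min\{\n b_{L^1},4^{-j}\n{\nabla^2b}_{L^1}\}$ we get $2^j\n{\Delta_jb}_{L^1}\le C\lambda\min\{2^j\rho,(2^j\rho)^{-1}\}$. Now apply Young's inequality for sequences.
\end{proof}

The next lemma replaces a stress by a point stress. We also use it for functions independent of $\sigma$, taking $I=(0,1)$.

\begin{lemm}\label{point}
Let $R>0$, $h(r)=R/(r(r+R))$ and $k\in\{2,3\}$. Let $\gamma(r)$ be one of $h(r)$, $r^{-1}$, $r^{-3/2}$. Let $\ell\ge1$ be non-increasing, with $|\ell(r)-\ell(\rho)|\le|\log(r/\rho)|$. Suppose that $I$ is an interval and that
\[
\int_I|\nabla^jD(\sigma,z)|\,d\sigma\le\frac{\gamma(r)}{r^j}\quad(j=0,1),\qquad|\mu(\sigma,z)|\le\frac{h(r)}{r\ell(r)^k}.
\]
Then, with an absolute constant $C$,
\[
\int_I\Big|(D(\sigma)*\mu(\sigma))(z)-D(\sigma,z)\int_{|y|<r}\mu(\sigma,y)\,dy\Big|\,d\sigma\le C\frac{\gamma(r)}{\ell(r)^k}.
\]
\end{lemm}
\begin{proof}
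We integrate $|D(\sigma,z-y)-1_{|y|<r}D(\sigma,z)|$ first in $\sigma$, and then against the majorant of $\mu$. Note that $h(r)\le1/r$, that $\gamma(r/2)\le4\gamma(r)$, and that $r\gamma(r)$ is non-increasing. Up to constants, the regions $|y|<r/2$, $r/2\le|y|\le2r$ and $|y|>2r$ contribute at most
\[
\frac{\gamma(r)}r\int_0^r\frac{d\rho}{\ell(\rho)^k},\qquad
\frac{h(r)}{r\ell(r)^k}\int_0^{3r}\gamma(\rho)\rho\,d\rho,\qquad
\gamma(r)\int_{r}^\infty\frac{r\,d\rho}{\rho^2\ell(\rho)^k},
\]
where the first bound uses the mean value theorem. Each is at most $C\gamma(r)\ell(r)^{-k}$. For the first, use that $\ell$ is non-increasing. For the second, use $\int_0^{3r}\gamma\rho\,d\rho\le Cr\gamma(r)/h(r)$. For the third, use $\ell(r)\le\ell(\rho)(1+\log(\rho/r))$.
\end{proof}

\subsection{A model equation}
The following plays the role of the sequence model in \cite{F2}.

\begin{lemm}\label{ode}
Let $N\ge1$, $a\in\R$, and $|g(\tau)|\le\tau^{-3}(\alpha+\beta e^{-(\tau-N)/2})$ for $\tau\ge N$. Then
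\[
A(\tau)=\frac{aN^2}{\tau^4}-\int_N^\tau\frac{\sigma^4}{\tau^4}\Re g(\sigma)\,d\sigma+i\int_\tau^\infty\frac{\tau^4}{\sigma^4}\Im g(\sigma)\,d\sigma
\]
satisfies $A'+4\bar A/\tau=-g$, $\Re A(N)=aN^{-2}$ and $\tau^2|A|\le|a|+\alpha+4\beta/N$.
\end{lemm}
\begin{proof}
The equation follows by differentiation. Each of the two integrals is at most $\tau^{-2}(\alpha/2+2\beta/\tau)$ in absolute value.
\end{proof}

\section{Oseen equations}\label{s3}
\subsection{The background flow}
Let $N\ge1$. For $n\ge1$ and $0\le j\le3$, let $B_{n,j}$ be the disc with center $c_{n,j}=i^j2^{-n}$ and radius $\rho_n=2^{-n-2}$. These discs are disjoint. Put
\[
N_n=N2^{|n|/8}\ \ (n\in\Z),\qquad\tau_n(r)=N_n+\log_+\frac{\rho_n}r,\qquad\tau_*(z)=N\max\{|z|,|z|^{-1}\}^{1/8}.
\]
Inside $B_{n,j}$ we use polar coordinates $(r,\theta)$ about $c_{n,j}$ and set $\tau=\tau_n(r)$. Outside the discs we set $\tau=\tau_*$. Let $d$ be the distance to $\Sigma=\{0\}\cup\{c_{n,j}\}_{n,j}$, so that $d=r$ in the discs and $d\simeq|z|$ elsewhere. Then
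\begin{equation}\label{int}
\tau\ge N,\qquad\int_{\R^2}d^{-2}\tau^{-2}\le C/N.
\end{equation}
Define $v=\nabla^\perp\Psi$, where $\Psi=-4\chi(r/\rho_n)\tau^{-1}\sin4\theta$ in $B_{n,j}$ and $\Psi=0$ elsewhere. We have $v(iz)=iv(z)$ and $|\nabla^kv|\le C_kd^{-1-k}\tau^{-1}$. In $B_{n,j}$,
\begin{equation}\label{v}
v=\frac{16\cos4\theta}{r\tau}e^{i\theta}+O\Big(\frac{N^{-1}+1_{r>\rho_n/2}}{r\tau}\Big),\qquad\int_0^{2\pi}v^2\,d\theta=0.
\end{equation}
The last identity holds because $v^2$ changes sign under $\theta\mapsto\theta+\pi/2$. Cutting $\Psi$ dyadically in $r$, we write $v$ in $B_{n,j}$ as a sum of divergence-free bumps of size $C/(N_n+k)$ at scale $2^{-k}\rho_n$, $k\ge0$. Lemma \ref{bump} gives
\begin{equation}\label{vB}
\n v_{\dB^1_{1,q}}\le C_q\sum_{n\ge1}N_n^{1/q-1}\le C_qN^{1/q-1}\qquad(q>1).
\end{equation}

\subsection{Principal part and error estimates}
Let $X$ be the space of fields with $w(iz)=iw(z)$ and $\n w_X=\n{d\tau^2w}_{L^\infty}<\infty$. Let $Y$ be the space of sequences $A=\{A_n\}_{n\ge1}$ of continuous functions $A_n:[N_n,\infty)\to\CC$ with $\n A_Y=\sup_{n,\tau}\tau^2|A_n(\tau)|<\infty$. For such $A$, and for $m\in L^1$ with $m(iz)=-m(z)$, define
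\begin{gather*}
\mc WA(z)=\sum_{n,j}(-1)^jK(z-c_{n,j})A_n\big(\tau_n(|z-c_{n,j}|)\big),\\
(\mc Am)_n(\tau_n(r))=\int_{|y-c_{n,0}|<r}m\,dy\quad(0<r\le\rho_n),\qquad\mc Em=\mc Sm-\mc W\mc Am.
\end{gather*}
The series $\mc W\mc Am$ converges absolutely off $\Sigma$, even if $\mc Am\notin Y$. Since $K(iz)(-A)=iK(z)A$, the fields $\mc WA$ and $\mc Em$ have the symmetry required in $X$.

\begin{lemm}\label{WE}
The following hold with $C$ independent of $N$.
\begin{enumerate}
\item We have $\n{\mc WA}_X\le C\n A_Y$, and in $B_{n,0}$,
\[
\Big|r^2\int_0^{2\pi}2v\,\mc WA\,d\theta-\frac4\tau\overline{A_n(\tau)}\Big|\le\frac{C\n A_Y}{\tau^3}\Big(\frac1N+e^{-(\tau-N_n)/2}\Big).
\]
\item If $m(iz)=-m(z)$ and $|m|\le d^{-2}\tau^{-k}$ with $k\in\{2,3\}$, then $|\mc Em|\le Cd^{-1}\tau^{-k}$.
\end{enumerate}
\end{lemm}
\begin{proof}
Put $P_n(z)=N_n^{-k}2^n(1+2^n|z|)^{-2}$. Since $k/8<1$,
\begin{equation}\label{P}
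\sum_{n'\in\Z}P_{n'}\le\frac C{|z|\tau_*^k}\le\frac C{d\tau^k}\times
\begin{cases}e^{-(\tau-N_n)/2}&\text{in }B_{n,j},\\1&\text{outside the discs.}\end{cases}
\end{equation}
In $B_{n,j}$ we used $d/|z|\simeq e^{-(\tau-N_n)}$ and $\tau/\tau_*\le C(1+\tau-N_n)$.

(1) Take $k=2$ and $\n A_Y=1$. Since $\sum_j(-1)^j=0$, the sum of the four terms of $\mc WA$ with index $n$ is $O(P_n)$ outside $\bigcup_jB_{n,j}$. Inside one of these discs, the three terms with other centers are also $O(P_n)$. So \eqref{P} gives the first bound, together with
\[
\mc WA=K(re^{i\theta})A_n(\tau)+O(r^{-1}\tau^{-2}e^{-(\tau-N_n)/2})\quad\text{in }B_{n,0}.
\]
The second bound follows from \eqref{K}, \eqref{v} and
\[
\frac8{\pi\tau}\int_0^{2\pi}e^{2i\theta}\cos4\theta\,\Re(A_ne^{-2i\theta})\,d\theta=\frac4\tau\overline{A_n}.
\]

(2) For $n\in\Z$, restrict $m$ to the part of $\{2^{-n}\le|y|<2^{1-n}\}$ outside the discs. This restriction is $O(4^nN_n^{-k})$, and it has mean zero by symmetry. It therefore contributes $O(P_n)$ to $\mc Em$. In coordinates centered at $c_{n,j}$, the disc $B_{n,j}$ contributes
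\[
\int_{|y|<\rho_n}\big(K(z-y)-1_{|y|<r}K(z)\big)m(y)\,dy.
\]
By Lemma \ref{point} with $R=\rho_n$, this is $O(r^{-1}\tau_n(r)^{-k})$. For $r\ge2\rho_n$, the mean value theorem gives the bound $C\rho_nr^{-2}N_n^{-k}$. Hence this contribution is $O(d^{-1}\tau^{-k})$ in $B_{n,j}$ and $O(P_n)$ outside it. Summing with \eqref{P} proves (2).
\end{proof}

\subsection{An a priori estimate}
In this subsection $v$ is a general vector field. We measure its component of angular frequency $4$ by
\[
[v]=\sup_{x,c}\Big|\int_{\R^2}c(r)\frac{e^{3i\theta}}r\,v(x+z)\,dz\Big|,
\]
where $dz$ is area measure, $x\in\R^2$, and $c\in C_c^\infty((0,\infty);\CC)$ satisfies $|(r\partial_r)^kc|\le1$ for $k\le2$.

\begin{prop}\label{apriori}
There is $\varepsilon_1>0$ with the following property. Let $v,w\in L^2$ be divergence-free, with $\n v_{L^2}+[v]\le\varepsilon_1$. If $H\in L^{4/3}$ and
\[
-\Delta w+\PP\partial(2vw)=\PP\div H,
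\]
then $\n w_{L^4}\le C\n H_{L^{4/3}}$.
\end{prop}

We give two lemmas. The first will be used to verify the hypothesis on $[v]$.

\begin{lemm}\label{four}
If $u\in L^2$ and $-\Delta u=\PP\div G+f_0$, then $[u]\le C(\n G_{L^1}+\n{f_0}_{\dB^{-3}_{\infty,1}})$.
\end{lemm}
\begin{proof}
Write $\PP\div G=\PP\partial m+\nabla^\perp b$, where $m$ and $b$ are linear combinations of the entries of $G$. Then $u_1=(-\Delta)^{-1}\PP\div G$ equals $-K*m-i(2\pi\bar z)^{-1}*b$. Each kernel $k\in\{1/z,\ z/\bar z^2,\ 1/\bar z\}$ satisfies $\int_0^{2\pi}k(re^{i\theta})e^{3i\theta}d\theta=0$. Hence, for $y\ne0$,
\[
\int_0^\infty\Big|\int_0^{2\pi}k(re^{i\theta}-y)e^{3i\theta}d\theta\Big|dr
\le\int_{|z|<2|y|}\frac{dz}{|z||z-y|}+C\int_{2|y|}^\infty\frac{|y|}{r^2}dr\le C.
\]
Fubini's theorem gives $[u_1]\le C\n G_{L^1}$. By Lemma \ref{bump}, the functions $c(r)e^{3i\theta}/r$ are bounded in $\dB^1_{1,\infty}$. Therefore $[u-u_1]\le C\n{u-u_1}_{\dB^{-1}_{\infty,1}}\le C\n{f_0}_{\dB^{-3}_{\infty,1}}$.
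\end{proof}

Let $\mc D$ be the Banach algebra with norm $\n a_{\mc D}=\n a_{L^\infty}+\n{\nabla a}_{L^2}$.

\begin{lemm}\label{wente}
For $a\in\mc D$, $b\in\mc D\cap L^4$ and $v\in L^2$,
\[
\n{\mc C(a\mc B(b\bar v))}_{\mc D\cap L^4}\le C\n a_{\mc D}\n b_{\mc D\cap L^4}(\n v_{L^2}+[v]).
\]
\end{lemm}
\begin{proof}
Normalize $a$ and $b$ to have norm one. Then $\n{a\mc B(b\bar v)}_{L^{4/3}\cap L^2}\le C\n v_{L^2}$, so only the $L^\infty$ bound needs proof. The Cauchy integral converges absolutely at almost every point, and we translate such a point to the origin. It suffices to bound $\int\alpha z^{-1}\mc B(b\bar v)$ uniformly in $R>1$, where $\alpha=(\chi(r/R)-\chi(Rr))a$. Note that $\n\alpha_{\mc D}\le C$.

From $\alpha/z=\db(\alpha\bar z/z)-(\bar z/z)\db\alpha$ we obtain
\[
\mc B\Big(\frac\alpha z\Big)=-\alpha\frac{\bar z}{z^2}+\frac{\bar z}z\partial\alpha-\mc B\Big(\frac{\bar z}z\db\alpha\Big).
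\]
The last two terms are bounded in $L^2$. Thus
\[
\int\frac\alpha z\mc B(b\bar v)=-\int\alpha b\,\frac{e^{-3i\theta}}r\bar v+O(\n v_{L^2}).
\]
Let $c(r)$ be the circular mean of $\alpha b$, mollified at unit scale in the variable $\log r$. Then $c\in C_c^\infty((0,\infty))$ and $|(r\partial_r)^kc|\le C$ for $k\le2$. Poincar\'e's inequality in the variables $(\log r,\theta)$ gives $\n{(\alpha b-c)/r}_{L^2}\le C\n{\nabla(\alpha b)}_{L^2}\le C$. Replacing $\alpha b$ by $c$ therefore costs $C\n v_{L^2}$. The remaining integral is at most $C[v]$, by complex conjugation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Take the curl of the equation and test it with a real Schwartz function $\zeta$. For $S=\partial^2\zeta$ we have $\n{\nabla^2\zeta}_{L^4}\le C\n S_{L^4}$, and hence
\begin{equation}\label{test}
\Big|\Im\int w(4\db S+2vS)\Big|\le C\n H_{L^{4/3}}\n S_{L^4}.
\end{equation}
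This extends to every $S\in\mc D\cap L^4$ for which $\db^2S$ is real. Indeed, $G=\mc B^{-1}S\in L^4$ satisfies $\partial\db G=\db^2S$, so $\Im G$ is harmonic and vanishes. Approximate $G$ in $L^4\cap\dot H^1$ by real Schwartz functions $G_n$ whose Fourier transforms vanish near $0$. For $\zeta_n=(\partial\db)^{-1}\phi_\delta*G_n$ we have $\partial^2\zeta_n\to\phi_\delta*S$ in $\mc D\cap L^4$. So \eqref{test} holds for $\phi_\delta*S$. We then let $\delta\to0$, using dominated convergence and $vw\in L^1$.

For $\varphi\in L^2$ put $\Pi\varphi=(\varphi+\mc B\bar\varphi)/2$. Since $\div w=0$ means $\mc Bw=-\bar w$,
\begin{equation}\label{Pi}
\db\Pi\varphi=\Re\db\varphi,\qquad\Im\int w\,\Pi\varphi=\Im\int w\varphi.
\end{equation}
Write $v=2i\db\psi$ with $\psi$ real, and set $E=e^{i\psi/2}$. Then $|E|=1$, $\n E_{\mc D}\le C$ and $4\db E=vE$. Given $\varphi\in C_c^\infty(\R^2;\CC)$, consider
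\[
S=\tfrac14\bar E\,\mc C\big(E\,\Pi\varphi-E\,\mc B(\bar S\bar v)\big).
\]
The term containing $\varphi$ belongs to $\mc D\cap L^4$. By Lemma \ref{wente}, the right side is a contraction on this space if $\varepsilon_1$ is small. Its fixed point satisfies $\n S_{L^4}\le C\n\varphi_{L^{4/3}}+C\varepsilon_1\n S_{L^4}$, and therefore $\n S_{L^4}\le C\n\varphi_{L^{4/3}}$.

Applying $\db$ to $ES$ gives $4\db S=\Pi(\varphi-2vS)$. By \eqref{Pi}, $\db^2S$ is real and $\Im\int w(4\db S+2vS)=\Im\int w\varphi$. So \eqref{test} yields $|\Im\int w\varphi|\le C\n H_{L^{4/3}}\n\varphi_{L^{4/3}}$, and the proposition follows by duality.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s4}
Let $v$ be the background flow of Section \ref{s3}, and put $f=-\Delta v$. This force is divergence-free and supported in the unit disc. We look for $u=v+w$ with $w=\mc S(u^2)$.

For $(A,e)\in Y\times X$ set $w=\mc WA+e$ and $u=v+w$. In $B_{n,0}$ define
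\[
g_n(\tau)=r^2\int_0^{2\pi}u^2\,d\theta-\frac4\tau\overline{A_n}
=\Big(r^2\int_0^{2\pi}2v\,\mc WA\,d\theta-\frac4\tau\overline{A_n}\Big)+r^2\int_0^{2\pi}(2ve+w^2)\,d\theta,
\]
where the second equality uses \eqref{v}. Given $s\in[-1,1]^\N$, let $\widetilde A_n$ be the function of Lemma \ref{ode} with data $(N_n,s_n,g_n)$. Define
\[
\Phi_s(A,e)=(\widetilde A,\widetilde e),\qquad\widetilde e=\mc E(u^2).
\]

Equip $Y\times X$ with the norm $\n A_Y+L\n e_X$, where $L\ge1$, and consider its closed ball of radius $R$, where $1\le R\le N$. On this ball $\n w_X\le CR$ and $|u|\le Cd^{-1}\tau^{-1}$. Take two points $(A,e)$, $(A^\sharp,e^\sharp)$ of the ball at distance $\eta$. By Lemma \ref{WE}(1),
\begin{gather*}
|u^2-(u^\sharp)^2|\le C\eta\,d^{-2}\tau^{-3},\\
|g_n-g_n^\sharp|\le C\tau^{-3}\big(\n{e-e^\sharp}_X+RN^{-1}\eta+\eta e^{-(\tau-N_n)/2}\big).
\end{gather*}
Lemmas \ref{WE}(2) and \ref{ode} then give
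\begin{gather*}
\n{\widetilde e-\widetilde e^\sharp}_X\le C_1N^{-1}\eta,\qquad
\n{\widetilde A-\widetilde A^\sharp}_Y\le C_1(L^{-1}+RN^{-1})\eta,\\
\n{\Phi_s(0,0)}\le1+C_1L,
\end{gather*}
with $C_1\ge1$ independent of $L,R,N,s$. Take $L=4C_1$ and $R=2(1+C_1L)$. For all large $N$, the map $\Phi_s$ sends the ball into itself and has Lipschitz constant at most $1/2$.

At the fixed point, $A_n'=-r^2\int_0^{2\pi}u^2d\theta=(\mc A(u^2))_n'$, and both functions vanish at $\tau=\infty$. Hence $A=\mc A(u^2)$, and $w=\mc W\mc A(u^2)+\mc E(u^2)=\mc S(u^2)$. So $u_s=u$ solves \eqref{sNS}. The parameter is recovered from the solution by
\[
s_n=N_n^2\Re\int_{B_{n,0}}u_s^2,
\]
so $s\mapsto u_s$ is injective. It is Lipschitz into $L^2$, because $\n{\Phi_s-\Phi_{s'}}\le\n{s-s'}_{\ell^\infty}$ and $X\hookrightarrow L^2$.

It remains to estimate the Besov norms. On the disc with center $z\notin\Sigma$ and radius $d(z)/4$, the weights $d$ and $\tau$ vary by bounded factors. Rescale this disc to unit size by the Navier--Stokes scaling. Then $\n w_{L^\infty}\le C\tau(z)^{-2}$, $\n v_{C^3}\le C\tau(z)^{-1}$, and $w$ solves the Stokes system with force $-\div(u\otimes u)$. The interior $L^p$ and Schauder estimates bound $w$ by $C\tau(z)^{-2}$ successively in $C^{0,1/2}$, $C^{1,1/2}$ and $C^{2,1/2}$ on smaller discs. Thus $|\nabla^kw|\le Cd^{-1-k}\tau^{-2}$ for $k\le2$. A Whitney partition of unity on $\R^2\setminus\Sigma$, Lemma \ref{bump} and \eqref{int} give
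\[
\n w_{\dB^1_{1,1}}\le C\int d^{-2}\tau^{-2}\le C/N.
\]
Together with \eqref{vB}, this shows that $\n f_{\dB^{-1}_{1,q}}+\n{u_s}_{\dB^1_{1,q}}\le C_qN^{1/q-1}$ for every $q>1$. Also $\n{u_s}_{L^2}\le CN^{-1/2}$ by \eqref{int}. Taking $N$ large finishes the proof.\qed

\section{Proof of Theorem \ref{thm2}}\label{s5}
(1) Let $u^+,u^-$ be two such solutions, and put $v=(u^++u^-)/2$ and $w=u^+-u^-$. Lemma \ref{four} with $G=F-u^\pm\otimes u^\pm$ gives $\n v_{L^2}+[v]\le C\varepsilon_0$. Since $-\Delta w+\PP\partial(2vw)=0$, Proposition \ref{apriori} gives $w=0$ if $\varepsilon_0$ is small.

(2) Put $v=(u-\phi_\delta*u)/2$. By Lemma \ref{four},
\[
[v]\le C\n{u\otimes u-\phi_\delta*(u\otimes u)}_{L^1},
\]
so $\n v_{L^2}+[v]\le\varepsilon_1$ for small $\delta$. We have $u^2=2vu+(\phi_\delta*u)u$, and the last term is in $L^{4/3}$. Proposition \ref{apriori} gives $u\in L^4$. Then $\nabla u\in L^2$ by \eqref{sNS}, and testing the equation with $u$ gives $\nabla u=0$. Hence $u=0$.

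(3) On a disc $B\Subset\Omega$ write $u=\nabla^\perp\psi$ with $\psi\in H^1(B)$. For real $\eta\in C_c^\infty(B)$, put $u_\eta=\nabla^\perp(\eta\psi)$ and
\[
\mc L_\eta=\Im\partial\big(-\Delta u_\eta+\partial(uu_\eta)\big).
\]
This distribution has compact support in $B$ and annihilates affine functions. By the equation for $u$,
\[
\mc L_\eta=\eta\Im\partial f-\tfrac12[\Delta^2,\eta]\psi+\Im\big([\partial^2,\eta]u^2+\partial^2(\psi u\nabla^\perp\eta)\big),
\]
where the brackets are commutators. Each term is a bounded functional on $W^{2,4}(B)$, since $\psi\in H^1$, $u^2\in L^1$, $\psi u\in L^{4/3}$ and $W^{2,4}(B)\subset C^1(\bar B)$. By Poincar\'e's inequality, $|\langle\mc L_\eta,\zeta\rangle|\le C\n{\nabla^2\zeta}_{L^4(B)}$, with $C$ depending on $u,f,\eta$. The Hahn--Banach theorem gives a matrix $H_\eta\in L^{4/3}$, supported in $\bar B$, with $2\mc L_\eta=\operatorname{curl}\div H_\eta$. Thus
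\begin{equation}\label{loc}
-\Delta u_\eta+\PP\partial(uu_\eta)=\PP\div H_\eta\quad\text{on }\R^2.
\end{equation}

Choose $\eta'\in C_c^\infty(B)$ equal to $1$ near the support of $\eta$, and put $v=(u_{\eta'}-\phi_\delta*u_{\eta'})/2$. By \eqref{loc} for $\eta'$, we have $-\Delta u_{\eta'}=\PP\div G$ with $G\in L^1$. As in (2), it follows that $\n v_{L^2}+[v]\le\varepsilon_1$ for small $\delta$. Since $uu_\eta=2vu_\eta+(\phi_\delta*u_{\eta'})u_\eta$, Proposition \ref{apriori} gives $u_\eta\in L^4$.

So $u\in L^4_{\rm loc}(\Omega)$. Interior estimates for the Stokes system now give $u\in H^1_{\rm loc}$, and smoothness by iteration. On $\T^2$, testing the unforced equation with the smooth field $u$ gives $\nabla u=0$.\qed

\section{Proof of Theorem \ref{thm3}}\label{s6}
\subsection{A moving point stress}
Let $Z(t)=\delta\sum_{n\ge0}4^{-n}\cos(16^nt)$, regarded as a path on the real axis. For all $s,t$ and every interval $I$ with $|I|\le1$,
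\begin{equation}\label{Z}
|Z(t)-Z(s)|\le C\delta|t-s|^{1/2},\qquad\iint_{I\times I}|Z(s)-Z(s')|^2\,ds\,ds'\ge c\delta^2|I|^3.
\end{equation}
The first bound follows by splitting the series where $16^n|t-s|\simeq1$. For the second, take the least $n$ with $3\pi16^{-n}\le|I|$. Then $I$ contains points $t_0\in2\pi16^{-n}\Z$ and $t_1=t_0+\pi16^{-n}$. The terms of index greater than $n$ agree at these points, so $|Z(t_1)-Z(t_0)|\ge\delta(2-\pi/3)4^{-n}$. By the first bound, half of this gap persists within distance $c|I|$ of $t_0$ and $t_1$. We take $\delta$ so small that $|Z(t)-Z(s)|\le|t-s|^{1/2}/2$.

Let $\mc K(t,z)$ be the real-linear kernel of $-e^{t\Delta}\PP\partial$. It solves the heat equation and satisfies $\mc K(t,\bar z)\bar A=\overline{\mc K(t,z)A}$. It also obeys the classical Oseen kernel bounds $|\nabla^j\mc K|\le C_j(r+\sqrt t)^{-3-j}$; see \cite{LRb}. For $0<t\le1$ define
\[
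\Gamma_t(\sigma,z)=1_{\sigma<t}\,\mc K(t-\sigma,z+Z(t)-Z(\sigma)),\qquad U(t,z)=\int_0^t\Gamma_t(\sigma,z)1\,d\sigma.
\]
Thus $U$ is the flow generated by a unit point stress moving along $Z$, seen from $Z(t)$. We use the weights
\[
h(t,r)=\frac{\sqrt t}{r(r+\sqrt t)},\qquad\ell(t,r)=\log\Big(\frac1r+\frac1{\sqrt t}\Big),\qquad\beta(t)=\log\frac1{\sqrt t}.
\]
As $t$ increases, $h$ increases and $\ell$ decreases. Moreover,
\begin{equation}\label{hl}
\partial_r\ell=-h,\qquad\int_{|z|>r}h^2\,dz\le2\pi(\ell-\beta),\qquad\ell-\beta=\log(1+\sqrt t/r).
\end{equation}
For $j=0,1$ and $0<s<t$ we have $|\nabla^j\Gamma_t(\sigma,z)|\le C(r+\sqrt{t-\sigma})^{-3-j}$, and
\begin{equation}\label{G}
\int_0^t|\nabla^j\Gamma_t|\,d\sigma\le\frac{Ch}{r^j},\qquad\int_0^t|\nabla^j(\Gamma_t-\Gamma_s)|\,d\sigma\le\frac{C(t-s)^{1/4}}{r^{3/2+j}}.
\end{equation}
To check the second bound, note that for $\sigma<s$ the mean value theorem bounds the integrand by $C\varrho^{-3-j}\min\{1,\sqrt{t-s}/\varrho\}\le C(t-s)^{1/4}\varrho^{-7/2-j}$, where $\varrho=r+\sqrt{s-\sigma}$. For $\sigma>s$ the integrand is at most $Cr^{-3/2-j}(t-\sigma)^{-3/4}$. The first bound in \eqref{G} gives $|U|\le Ch$.

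For the stationary point stress \eqref{K}, the square of the velocity has mean zero on every circle. The next lemma shows that the motion destroys this cancellation.

\begin{lemm}\label{aniso}
For a sufficiently small fixed $\delta>0$, there are $c_0\in(0,1)$ and $C$ such that, for all $0<t\le1$ and $r>0$,
\[
\int_{|z|>r}U(t,z)^2\,dz\ge c_0\big(\ell(t,r)-\beta(t)\big)-C.
\]
\end{lemm}
\begin{proof}
The integral is real by reflection symmetry. Let $U^r=e^{r^2\Delta}U(t)$. The kernel bounds give $|U^r|\le C/(r+|z|)$ and $|U^r-U|\le Cr^2|z|^{-3}$. So the integral differs from $\int_{\R^2}(U^r)^2$ by $O(1)$.

Regard $U$ as an $\R^2$-valued field and write $\xi=\lambda(\cos\varphi,\sin\varphi)$. Then
\[
\widehat U(t,\xi)=\frac{i\sin2\varphi}{4\pi\lambda^2}\,\xi^\perp\int_0^{t\lambda^2}e^{-a}e^{i\xi_1(Z(t)-Z(t-a/\lambda^2))}\,da.
\]
Plancherel's theorem, applied to $(U^r_1)^2-(U^r_2)^2$, gives
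\[
\int_{\R^2}(U^r)^2=\frac1{16\pi^2}\int_0^\infty e^{-2r^2\lambda^2}I(\lambda)\frac{d\lambda}\lambda,\qquad I(\lambda)=\iint_{[0,t\lambda^2]^2}e^{-a-b}J(\Theta)\,da\,db,
\]
where $\Theta=\lambda(Z(t-a/\lambda^2)-Z(t-b/\lambda^2))$ and
\[
J(\Theta)=-\int_0^{2\pi}\cos2\varphi\,\sin^22\varphi\,\cos(\Theta\cos\varphi)\,d\varphi=\frac\pi{16}\Theta^2+O(\Theta^4)
\]
uniformly in $\Theta\in\R$. By \eqref{Z}, $|\Theta|\le C\delta|a-b|^{1/2}$. If $t\lambda^2\ge1$, then \eqref{Z} also gives $\iint_{[0,1]^2}\Theta^2\ge c\delta^2$, and hence $I(\lambda)\ge c\delta^2-C\delta^4$. We fix $\delta$ so that this is positive. If $t\lambda^2\le1$, then $|I(\lambda)|\le Ct^2\lambda^4$. Integrating in $\lambda$ proves the lemma.
\end{proof}

\subsection{The fixed point}
We choose constants $\Lambda\ge1$, $M\ge2$ and $T\in(0,1)$ in this order, with $T$ so small that $\kappa=\Lambda M/\beta(T)\le1$. In this subsection $C$ is independent of all three. Put
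\[
\omega(t,s,r)=(t-s)^{1/4}\Big(\frac1r+\frac1{\sqrt s}\Big)^{1/2},\qquad\text{so that}\quad\log\frac ts\le4\omega.
\]
Let $\mc M$ be the set of continuous $\mu:(0,T]\times(\CC\setminus\{0\})\to\CC$ with $\mu(t,\bar z)=\overline{\mu(t,z)}$ such that
\begin{equation}\label{M}
|\mu|\le\frac{Mh}{r\ell^2},\qquad\frac1{\Lambda\ell}\le A\le\frac\Lambda\ell,\qquad|A(t,r)-A(s,r)|\le\frac{M\omega(t,s,r)}{\ell(t,r)^2}\quad(s<t).
\end{equation}
Here $A(t,r)=\int_{|z|<r}\mu(t,z)\,dz$, which is real. The set $\mc M$ is convex. It is closed under locally uniform convergence, because $h/(r\ell^2)$ is integrable in $z$. It contains $h/(2\pi r\ell^2)$, for which $A=1/\ell$.

For $\mu\in\mc M$ define
\begin{gather*}
u(t)=\int_0^t\Gamma_t(\sigma)*\mu(\sigma)\,d\sigma,\qquad Q(t,z)=\frac{u(t,z)}{A(t,|z|)},\\
\frac1{\widetilde A(t,r)}=\beta(t)+\int_{|z|>r}Q^2\,dz,\qquad\Phi(\mu)=(\widetilde AQ)^2.
\end{gather*}
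The fields $u$ and $Q$ inherit the reflection symmetry, so the last integral is real.

\begin{lemm}\label{fix}
The constants can be chosen so that $\Phi$ is well defined and has a fixed point in $\mc M$. At this point $\mu=u^2$.
\end{lemm}
\begin{proof}
\emph{Step 1: size of $Q$.} For $\sigma\le t$, the majorant of $\mu(t)$ in \eqref{M} also bounds $\mu(\sigma)$. By Lemma \ref{point} with $R=\sqrt t$, \eqref{G} and \eqref{M},
\[
|u-AU|\le\frac{CM}{\ell^2}\Big(h+\int_0^t\frac{\omega(t,\sigma,r)\,d\sigma}{(r+\sqrt{t-\sigma})^3}\Big)\le\frac{CMh}{\ell^2}.
\]
For the last inequality, use $\omega\le(t-\sigma)^{1/4}(r^{-1/2}+\sigma^{-1/4})$ and split the second resulting integral at $t/2$. Both terms contribute at most $C\min\{r^{-1},tr^{-3}\}\le Ch$. Dividing by $A$, we get
\begin{equation}\label{Q}
|Q-U|\le C\kappa h,\qquad|Q|\le Ch.
\end{equation}

\emph{Step 2: time regularity of $Q$.} Apply Lemma \ref{point} to $\Gamma_t-\Gamma_s$, with $\gamma=r^{-3/2}$. Since $A(\sigma,r)\le\Lambda/\ell(t,r)$ for $\sigma\le t$, and $M\le\ell$, we obtain
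\[
|u(t,z)-u(s,z)|\le C\Lambda(t-s)^{1/4}r^{-3/2}\ell(t,r)^{-1}.
\]
We also have $A(t)(Q(t)-Q(s))=u(t)-u(s)-Q(s)(A(t)-A(s))$ and $h(s,r)\omega(t,s,r)\le(t-s)^{1/4}r^{-3/2}$. It follows that
\begin{equation}\label{Qt}
|Q(t,z)-Q(s,z)|\le C\Lambda^2(t-s)^{1/4}r^{-3/2}.
\end{equation}

\emph{Step 3: invariance of $\mc M$.} By Lemma \ref{aniso}, \eqref{hl} and \eqref{Q},
\[
\beta-C+(c_0-C\kappa)(\ell-\beta)\le1/\widetilde A\le C\ell.
\]
When $\kappa$ is small, and hence $\beta$ is large, the left side is at least $c_0\ell/2$. We fix $\Lambda$, depending only on $c_0$ and $C$, so that $\widetilde A$ then satisfies the second condition of \eqref{M}.

In particular, $\widetilde A(t,0+)=0$. Differentiating the definition of $\widetilde A$ gives $\partial_r\widetilde A=r\int_0^{2\pi}\Phi(\mu)\,d\theta$. Therefore
\begin{equation}\label{At}
\widetilde A(t,r)=\int_{|z|<r}\Phi(\mu)\,dz.
\end{equation}
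By \eqref{Q}, $|\Phi(\mu)|\le C\Lambda^2h/(r\ell^2)$. By \eqref{Q} and \eqref{Qt},
\[
\Big|\frac1{\widetilde A(t,r)}-\frac1{\widetilde A(s,r)}\Big|\le\frac12\log\frac ts+C\Lambda^2(t-s)^{1/4}r^{-1/2}\le C\Lambda^2\omega.
\]
Hence $|\widetilde A(t,r)-\widetilde A(s,r)|\le C\Lambda^4\omega/\ell(t,r)^2$. We now take $M=C\Lambda^4$ with $C$ large, and then $T$ so small that $\kappa$ is as small as required above. Then $\Phi(\mc M)\subset\mc M$.

\emph{Step 4: compactness.} The first bound in \eqref{G} implies
\[
\int_0^t|\Gamma_t(\sigma,z)-\Gamma_t(\sigma,z')|\,d\sigma\le C|z-z'|^{1/2}(|z|^{-3/2}+|z'|^{-3/2}).
\]
With \eqref{M} and Step 2, this shows that the fields $u$ are locally equicontinuous on $(0,T]\times(\CC\setminus\{0\})$. So are $A$ and $\widetilde A$, by \eqref{M} and \eqref{At}. Hence $\Phi(\mc M)$ is relatively compact for locally uniform convergence. If $\mu_n\to\mu$ in $\mc M$, dominated convergence gives $\Phi(\mu_n)\to\Phi(\mu)$ pointwise, and therefore locally uniformly.

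By the Schauder--Tychonoff theorem, a continuous self-map with relatively compact image of a nonempty closed convex subset of a Fr\'echet space has a fixed point. At a fixed point of $\Phi$, \eqref{At} gives $\widetilde A=A$. Thus $\mu=(AQ)^2=u^2$.
\end{proof}

\subsection{Completion of the proof}
Write $\mc Tm(t)=-\int_0^te^{(t-s)\Delta}\PP\partial m(s)\,ds$. For $m\in L^\infty_tL^1_x$ this integral converges in $L^1$, since $\n{\mc K(t)}_{L^1}\le Ct^{-1/2}$.

(1) With $u$ from Lemma \ref{fix}, put $u_*(t,x)=u(t,x-Z(t))$ and $u_*(0)=0$. Then $u_*=\mc T(u_*^2)$, which is \eqref{NS} with $u_0=0$. Since $|u|\le Ch/\ell$, we have $\n{u_*(t)}_{L^2}^2\le C/\beta(t)$. By this bound and dominated convergence, $u_*\in C([0,T];L^2)$. Moreover,
\[
\int_{|z|<r}|u(t,z)|^2\,dz\ge A(t,r)\ge\frac1{\Lambda\ell(t,r)}.
\]
The right side is not $O(r)$ as $r\to0$. So $u_*(t)\notin L^4$ for $0<t\le T$, and in particular $u_*(t)\ne0$.

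For the Besov regularity, let $\rho=2^{-j}$. Bernstein's inequality and \eqref{M} give
\[
2^{-j}\n{\Delta_j\mu(s)}_{L^2}\le C\n{\mu(s)}_{L^1(r<\rho)}+C\rho\n{\mu(s)}_{L^2(r>\rho)}\le C/\ell(T,\rho).
\]
Consequently,
\[
\n{\Delta_ju_*(t)}_{L^2}\le C\int_0^t2^je^{-c4^j(t-s)}\n{\Delta_j\mu(s)}_{L^2}\,ds\le\frac{C\min\{1,4^jT\}}{\ell(T,2^{-j})}.
\]
This majorant lies in $\ell^q(\Z)$ for every $q>1$, and each $\Delta_ju_*$ is continuous in $L^2$. Hence $u_*\in C([0,T];\dB^0_{2,q})$.

(2) We use Leray's classical theorem that every divergence-free datum in $L^2(\R^2)$ generates a solution of \eqref{NS} in $C([0,\infty);L^2)\cap C((0,\infty);H^1)$. Let $u_L$ be this solution for $u_0$. Fix $t_0>0$ and put $b=u_L(t_0)\in L^2\cap L^4$. On an interval $(0,T')\subset(0,T)$ consider
\begin{equation}\label{pert}
w=e^{t\Delta}b+\mc T(2u_*w+w^2).
\end{equation}
Maximal regularity for the heat equation \cite{LRb} gives $\n{\nabla\mc Tm}_{L^8L^{4/3}}\le C\n m_{L^8L^{4/3}}$. Combining this with Sobolev's inequality, and using the $L^2$--$L^4$ heat estimate for the quadratic term, we get
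\begin{align*}
\n{\mc T(u_*w)}_{L^8L^4}&\le C\n{u_*}_{L^\infty L^2}\n w_{L^8L^4},\\
\n{\mc T(ww')}_{L^8L^4}&\le C(T')^{1/8}\n w_{L^8L^4}\n{w'}_{L^8L^4}.
\end{align*}
As $T'\to0$, both $\n{u_*}_{L^\infty L^2}$ and $\n{e^{t\Delta}b}_{L^8L^4}$ tend to $0$. So for small $T'$ the contraction principle solves \eqref{pert} in $L^8(0,T';L^4)$. The $L^{4/3}$--$L^2$ and $L^2$--$L^2$ norms of $e^{t\Delta}\PP\partial$ are $O(t^{-3/4})$ and $O(t^{-1/2})$. Hence $\mc T$ maps $L^8L^{4/3}$ and $L^4L^2$ into $C([0,T'];L^2)$, and $w\in C([0,T'];L^2)$.

The field $u_*+w$ solves \eqref{NS} with datum $b$, and it lies outside $L^4$ for almost every $t\in(0,T')$. Follow $u_L$ until time $t_0$, then $(u_*+w)(\cdot-t_0)$ until $t_0+T'$, and afterwards the Leray solution starting from the value reached. This gives a solution of \eqref{NS} in $C([0,\infty);L^2)$. The infimum of the positive times at which it is not in $L^4$ equals $t_0$. Different choices of $t_0$ therefore give different solutions.\qed

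\end{document}
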